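\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Xn}{\mathcal{L}_n}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vre}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On the bottom of the Mordell-Gruber spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Minkowski's theorem, a unimodular lattice in $\R^n$ has a nonzero point in every closed symmetric axis-parallel box of volume $2^n$. We show that when $n$ is a power of two, there is a number field lattice for which a volume polynomial in $n$ suffices, for boxes of every shape and every center. It follows that in all dimensions the infimum of the Mordell constant is at most $2^{-n+o(n)}$. We also show that along powers of two, the least generic value of the Mordell constant, over the finite homogeneous measures which are not carried by compact orbits, is exactly $2^{-n+o(n)}$. The main tool is a concentration inequality for the intersection of a pseudorandom set with a random subspace over a finite field.
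\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mordell's inverse problem}
A \emph{box} in $\R^n$ is a product of $n$ bounded intervals. For a lattice $\Lambda\subset\R^n$ and a measurable set $B$ we write $\Vol_\Lambda(B)=\Vol(B)/\covol(\Lambda)$. A box centered at the origin is \emph{admissible} if $0$ is the only point of $\Lambda$ in its interior. The \emph{Mordell constant} of $\Lambda$ is
\[
\kappa(\Lambda)=2^{-n}\sup\{\Vol_\Lambda(B): B \text{ is admissible}\}.
\]
Its values form the \emph{Mordell-Gruber spectrum}. Minkowski's linear forms theorem says that $\kappa\le1$. Mordell \cite{Mo} asked by how much this can be improved for a single system of linear forms, that is, he asked for the size of
\[
\kappa_n=\inf\{\kappa(\Lambda):\Lambda\subset\R^n\}.
\]
Siegel proved that $\kappa_n>0$, and Shapira and Weiss \cite{SW2} proved that $\kappa_n\ge n^{-n/2}$. See \cite[Chap.~3]{GL} for the history.

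We are concerned with upper bounds. These are hard to obtain, because one lattice must meet a noncompact family of boxes. A random lattice is of no use, since $\kappa=1$ almost everywhere on the space $\Xn$ of unimodular lattices \cite{SW1}. The upper bounds known to us come from explicit lattices of small dimension \cite{GR,Ra} and the identity
\begin{equation}\label{eq:product}
\kappa(\Lambda_1\oplus\Lambda_2)=\kappa(\Lambda_1)\kappa(\Lambda_2).
\end{equation}
For example, Ramharter's value $\kappa_3=0.578\ldots$ gives $\kappa_n=O(0.834^n)$. It also follows from \eqref{eq:product} that $\lim\kappa_n^{1/n}$ exists.

Let $A\subset\SL_n(\R)$ be the positive diagonal group. As in \cite{SW1}, a \emph{number field lattice} is one whose $A$-orbit is compact. A rank $n$ subgroup of a totally real field of degree $n$, placed in $\R^n$ by the real embeddings, is such a lattice up to homothety. Our first result removes almost all of the factor $2^n$ in Minkowski's theorem.

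\begin{thm}\label{thm:mordell}
There is an absolute constant $C$ such that whenever $n\ge2$ is a power of two, some number field lattice $\Lambda\subset\R^n$ satisfies
\[
\kappa(\Lambda)\le n^C\,2^{-n}.
\]
For every $n\ge2$ we have $\kappa_n\le n^{C\log n}\,2^{-n}$. In particular $\lim\kappa_n^{1/n}\le\frac12$.
\end{thm}

\subsection{Counting in arbitrary boxes}
Theorem \ref{thm:mordell} is a consequence of a more precise statement, in which the boxes need not be symmetric.

\begin{thm}\label{thm:count}
For every $\rho\ge1$ there are $C,c>0$ with the following property. Every totally real field of degree $n\ge2$ and discriminant at most $\rho^{2n}$ contains a lattice $\Lambda$ such that, for all boxes $B$,
\begin{equation}\label{eq:uniform}
v=\Vol_\Lambda(B)\ge n^C\quad\Longrightarrow\quad\bigl|\#(\Lambda\cap B)-v\bigr|\le v^{1-c}.
\end{equation}
\end{thm}

Class field towers supply such fields, with one value of $\rho$, in every degree which is a power of two. The polynomial threshold in \eqref{eq:uniform} is optimal apart from the value of $C$. Indeed, Bukh and Chao \cite[Theorem 1]{BC} proved a bound which implies that every unimodular lattice misses boxes of volume arbitrarily close to $2n/e$.

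The supremum of the volumes of the empty boxes is called the \emph{dispersion}. Bukh and Chao constructed point sets of dispersion polynomial in $n$, but these are not lattices. Number field lattices were known to have finite dispersion \cite{Te,Ul}, by arguments which lose at least an exponential factor in $n$. Lachmann and Wiart \cite{LW} suggested that lattices may be optimal in every dimension. Theorem \ref{thm:count} shows that in dimensions which are powers of two, they are optimal up to a polynomial factor.

\subsection{The least generic value}
An $A$-invariant probability measure $\mu$ on $\Xn$ is \emph{homogeneous} if it is the $H$-invariant measure on a closed orbit of a closed connected group $H\supset A$. Shapira and Weiss \cite{SW1} showed that $\kappa$ is then $\mu$-almost surely equal to its maximum $\kappa_\mu$ on the support, and that these generic values increase strictly with the support. Let $\kappa_n^+$ be the infimum of $\kappa_\mu$ over all such measures with $H\ne A$. For this quantity we prove matching bounds.

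\begin{thm}\label{thm:generic}
For every $n\ge2$ we have $\kappa_n^+\ge2^{1-n}$. There is an absolute constant $C$ such that if $n\ge 2$ is a power of two, then
\[
2^{1-n}\le\kappa_n^+\le2^{-n}\exp\bigl(C\sqrt{n\log n}\bigr).
\]
\end{thm}

Some restriction on $n$ is necessary in the upper bound: for prime $n$ the only measure in question is Haar measure, so $\kappa_n^+=1$. By a theorem of Einsiedler, Katok and Lindenstrauss \cite[Theorem 1.3]{EKL}, when $n\ge3$ every ergodic $A$-invariant probability measure of positive entropy is homogeneous with $H\neq A$. Thus the base $\frac12$ in Theorem \ref{thm:mordell} cannot be lowered by the generic points of any measure of positive entropy.

\subsection{The reduced spectrum}
The \emph{reduced spectrum} consists of the Mordell constants of the lattices which do not split as in \eqref{eq:product}. It contains the constants of all number field lattices. The next result shows that these occur at every scale down to the bound of Theorem \ref{thm:mordell}.

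\begin{cor}\label{cor:spectrum}
There is an absolute constant $C$ such that the following hold when $n\ge 2$ is a power of two.
\begin{enumerate}
\item[(i)] If $n^C2^{-n}\le x\le\frac12$, then $\kappa(\Lambda)\in(x,2x]$ for some number field lattice $\Lambda\subset\R^n$.
\item[(ii)] The reduced spectrum has an accumulation point between $2^{1-n}$ and $2^{-n}\exp(C\sqrt{n\log n})$.
\end{enumerate}
\end{cor}

\subsection{The method and its sources}
We choose $\Lambda$ at random between $p\OO$ and $\OO$, where $\OO$ is a ring of integers and the prime $p$ does not grow with $n$. All of these lattices share a group of affine symmetries, modulo which only $n^{O(n)}$ boxes of polynomial volume need to be tested. The main difficulty is to show that each test fails with probability at most $n^{-Cn}$, for a constant $C$ as large as we please.

Class field towers were used for lattice constructions by Litsyn and Tsfasman \cite{LT}. Random congruence sublattices in number fields, together with compactness modulo units, were used by Campello, Ling and Belfiore \cite{CLB} to construct codes for fading channels. Our count of points in exponentially large boxes adapts the method of Skriganov \cite{Sk}. The expansion of moments by linear dependencies goes back to Rogers \cite{Ro}, and the lower bound in Theorem \ref{thm:generic} is the classical Minkowski-Hlawka averaging.

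For the translates of one fixed convex body, equidistribution at polynomial volume was proved by Ordentlich, Regev and Weiss \cite{ORW} and sharpened by Lund \cite{Lu}. Their bounds for random subspaces hold for arbitrary sets, and in that generality the failure probability cannot be nearly as small as we need. Our new ingredient is Proposition \ref{prop:moment}, together with Lemma \ref{lem:nullity}.

\subsection{Organization of the paper}
Standard facts are collected in \S\ref{sec:general}. In \S\ref{sec:large} we estimate character sums over large boxes, and in \S\ref{sec:subspaces} we prove the concentration inequality. Theorems \ref{thm:mordell} and \ref{thm:count} are proved in \S\ref{sec:compact}. Theorem \ref{thm:generic} and Corollary \ref{cor:spectrum} are proved in \S\ref{sec:generic}.

\subsection{Caveat to the reader}
We do not prove that $\kappa(\Lambda)\ge2^{-n}$ for \emph{every} lattice. By \eqref{eq:product} and Theorem \ref{thm:mordell}, this inequality is equivalent to $\lim\kappa_n^{1/n}=\frac12$, and we leave it open. Our constants $C$ are very large, and we have not tried to optimize them.

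\section{Generalities}\label{sec:general}

For $x\in\R^n$ put $N(x)=\prod|x_i|$. Given $\rho\ge1$, we call a lattice $\Lambda\subset\R^n$ \emph{$\rho$-regular} if
\[
N(x)\ge\rho^{-n}\covol(\Lambda)\quad\text{for all nonzero }x\in\Lambda,
\]
and the same holds for the dual lattice $\Lambda^*$. Regularity is preserved by invertible diagonal matrices. We identify a totally real field of degree $n$ with its image in $\R^n$, so that $N$ is the absolute value of the norm.

\begin{lem}\label{lem:regular}
Let $\Lambda\subset\R^n$ be $\rho$-regular.
\begin{enumerate}
\item[(i)] Every box $B$ contains at most $1+\rho^n\Vol_\Lambda(B)$ points of $\Lambda$.
\item[(ii)] Every lattice between $p\Lambda$ and $\Lambda$ is $p\rho$-regular.
\end{enumerate}
Moreover, every fractional ideal in a totally real field of degree $n$ and discriminant at most $\rho^{2n}$ is $\rho$-regular.
\end{lem}

\begin{proof}
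A box with $\Vol_\Lambda<\rho^{-n}$ contains at most one lattice point, and (i) follows by slicing. For (ii), the intermediate lattice has covolume between $\covol(\Lambda)$ and $p^n\covol(\Lambda)$, and its dual lies in $p^{-1}\Lambda^*$. Finally, the nonzero elements of a fractional ideal $\fa$ satisfy $N(x)\ge N\fa$, the covolume of $\fa$ is at most $\rho^nN\fa$, and $\fa^*$ is again a fractional ideal.
\end{proof}

\begin{lem}\label{lem:modules}
Let $\OO$ be the ring of integers of a field $F$ of degree $d$, and let $r\in\{1,2\}$. Then $\OO^r$ has at most $4^dX^3$ submodules of index at most $X$. If the discriminant is at most $\rho^{2d}$ in absolute value, the class number is at most $(4\rho^3)^d$.
\end{lem}

\begin{proof}
The Dirichlet series counting submodules by index is $\zeta_F(s)$ for $r=1$ and $\zeta_F(s)\zeta_F(s-1)$ for $r=2$. At $s=3$ both are at most $\zeta(2)^{2d}\le4^d$. Every ideal class contains an integral ideal of norm at most $\rho^d$.
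\end{proof}

\begin{prop}[Golod-Shafarevich]\label{prop:tower}
There is $\rho$ such that for every power of two $n$, some totally real field of degree $n$ has discriminant at most $\rho^{2n}$.
\end{prop}

Indeed, there is a real quadratic field with an infinite totally real $2$-class field tower \cite{Roq}, and an infinite pro-$2$ group has open subgroups of every index $2^j$.

\section{Character sums over large boxes}\label{sec:large}

The point of the next result is that $a_0$ does not depend on $n$ or on $q$.

\begin{prop}\label{prop:large}
For every $\rho\ge1$ there is $a_0=a_0(\rho)\ge2^{10}$ such that the following holds. Let $\Lambda\subset\R^n$ be $\rho$-regular and let $B$ be a box with $v=\Vol_\Lambda(B)\ge a_0^n$. Then:
\begin{enumerate}
\item[(i)] $|\#(\Lambda\cap B)-v|\le v^{9/10}$.
\item[(ii)] If $q\ge2$ and $\chi$ is a nontrivial character of $\Lambda/q\Lambda$, then
\[
\Bigl|\sum_{x\in\Lambda\cap B}\chi(x)\Bigr|\le v^{9/10}+(1+q^{-2})^{-n}v.
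\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\Lambda$ is unimodular and that $B$ is a cube of side $a=v^{1/n}$. Put $b=\lfloor\frac12\log_2a\rfloor$.

\medskip
\noindent\textbf{Step 1.} For an interval $I$, let $\tau_I$ be the symmetric triangular probability density supported on $I$. Then
\[
\mathbf 1_{(0,1)}=\tfrac12\tau_{[0,1]}+\sum_{j\ge1}2^{-j-2}\bigl(\tau_{[0,2^{-j}]}+\tau_{[1-2^{-j},1]}\bigr).
\]
Taking the product over the coordinates, we write the indicator of the interior of $B$ as $v\sum_Pw_P\tau_P$. Here the $w_P$ are positive and sum to $1$, and $\tau_P$ is the product of triangular densities on a closed box $P$. Each side of $P$ has length $2^{-j_i}a$ and shares an endpoint with the corresponding side of $B$. Call $\sum j_i$ the \emph{level} of $P$.

Let $f$ be the part of the sum coming from levels less than $bn$, and let $\Omega$ be the union of the boxes of level $bn$. Then $\Omega$ contains $\partial B$ and all the boxes of higher level, so
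\[
0\le\mathbf 1_B-f\le\mathbf 1_\Omega.
\]
There are at most $2^n\binom{bn+n}{n}\le(2e(b+1))^n$ boxes of level $bn$, and each has volume $(2^{-b}a)^n\ge1$. By Lemma \ref{lem:regular}(i), both $\Vol(\Omega)$ and $\#(\Lambda\cap\Omega)$ are at most $\vre_1v$, where
\[
\vre_1=2\bigl(2e(b+1)\rho\,2^{-b}\bigr)^n.
\]

\medskip
\noindent\textbf{Step 2.} Let $P$ have level less than $bn$ and sides $2\ell_i$. Write $\chi(x)=e^{2\pi i\langle\xi,x\rangle}$ with $\xi\in q^{-1}\Lambda^*$, where we now allow $\xi=0$. Poisson summation gives
\[
\sum_{x\in\Lambda}\tau_P(x)\chi(x)=\sum_{\zeta\in\Lambda^*}\widehat{\tau_P}(\zeta-\xi),
\]
provided the right side converges absolutely, which we check below. Since $(\sin\pi t/\pi t)^2\le(1+t^2)^{-1}$, the term indexed by $\zeta$ is bounded in absolute value by
\[
\phi(z)=\prod_i(1+z_i^2)^{-1},\qquad z_i=\ell_i(\zeta_i-\xi_i).
\]
Distinct points $z,z'$ arising in this way satisfy $N(z-z')\ge R^n$, where $R=2^{-b-1}a/\rho$. We may assume that $R\ge1$. Then each half-open unit cube contains at most one of these points, so
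\[
\sum_z\phi(z)^{3/4}\le\Bigl(2\sum_{j\ge0}(1+j^2)^{-3/4}\Bigr)^n\le8^n.
\]
The inequality $(1+s^2)(1+t^2)\ge(s-t)^2$ gives $\phi(z)\phi(z')\le R^{-2n}$. Hence all values of $\phi$ other than the largest are at most $R^{-n}$, and their sum is at most $\vre_2=(8R^{-1/4})^n$.

If $\xi=0$, the largest value corresponds to the term $\widehat{\tau_P}(0)=1$. If $\xi\notin\Lambda^*$, then every $z$ satisfies $N(z)\ge(R/q)^n\geq q^{-n}$, and so
\[
\phi(z)\le(1+N(z)^{2/n})^{-n}\le(1+q^{-2})^{-n}.
\]

\medskip
\noindent\textbf{Step 3.} Summing over $P$, we obtain (i) and (ii) with $(2\vre_1+\vre_2)v$ in place of $v^{9/10}$. Since $\frac12\sqrt a<2^b\le\sqrt a$, we have $2\vre_1+\vre_2\le a^{-n/10}$ once $a$ is large in terms of $\rho$.
\end{proof}

A box with $\Vol_\Lambda<a_0^n$ lies in one with $\Vol_\Lambda=a_0^n$, so it contains at most $2a_0^n$ lattice points. This gives a version valid for all boxes. Put $\delta_\chi=1$ if $\chi$ is trivial, and $\delta_\chi=0$ otherwise.

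\begin{cor}\label{cor:all}
Let $\Lambda\subset\R^n$ be $\rho$-regular, let $q\ge 2$, and put $\theta=(1+q^{-2})^{-1}$. For every box $B$ and every character $\chi$ of $\Lambda/q\Lambda$,
\[
\Bigl|\sum_{x\in\Lambda\cap B}\chi(x)-\delta_\chi\Vol_\Lambda(B)\Bigr|\le2\theta^n\Vol_\Lambda(B)+2a_0^n.\tag*{\qed}
\]
\end{cor}

\section{Random subspaces}\label{sec:subspaces}

In this section $p$ is a prime and $E$ is an $n$-dimensional vector space over $\F_p$. The \emph{bias} of a probability measure $\sigma$ on $E$ is the maximum of $|\sum_x\sigma(x)\chi(x)|$ over the nontrivial characters $\chi$. The \emph{nullity} of $x=(x_1,\dots,x_j)\in E^j$ is
\[
\nu(x)=j-\dim\operatorname{span}(x_1,\dots,x_j).
\]

\begin{prop}\label{prop:moment}
Let $k\ge2$ be even, let $0<\alpha\le1$, and let $V,Q\ge1$ with $Vp^m\le p^{n-k}$. Suppose that $\sigma$ has bias at most $p^{-\alpha n}$, and that
\begin{equation}\label{eq:nullity}
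\EE_{x\sim\sigma^j}\,(Vp^m)^{\nu(x)}\le Q^k\qquad\text{for all }j\le k.
\end{equation}
Then a uniformly random subspace $W\subset E$ of codimension $m$ satisfies
\[
\EE\,\bigl(p^m\sigma(W)-1\bigr)^k\le4\bigl(4QV^{-\alpha/2}\bigr)^k.
\]
\end{prop}

\begin{proof}
Let $\sigma_0$ be the uniform probability measure on $E$, and put $\omega=\sigma-\sigma_0$. Let $\Phi:E\to\F_p^m$ be a uniformly random linear map, and put $Z=p^m\omega(\ker\Phi)$. The map $\Phi$ is onto with probability at least $1-p^{m-n}\ge\frac12$. Conditioned on this event, its kernel is distributed as $W$, and $Z=p^m\sigma(W)-1$. So it suffices to prove that $\EE Z^k\le2(4QV^{-\alpha/2})^k$.

A tuple $x\in E^k$ lies in $\ker\Phi$ with probability $p^{-m(k-\nu(x))}$. Also, $p^{m\nu(x)}$ is the number of $m\times k$ matrices $M$ over $\F_p$ whose rows are linear relations among the $x_j$. We write this condition as $Mx=0$. Therefore
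\begin{equation}\label{eq:expand}
\EE Z^k=\sum_{x\in E^k}p^{m\nu(x)}\prod_j\omega(x_j)=\sum_M\ \sum_{x:\,Mx=0}\ \prod_j\omega(x_j).
\end{equation}
We estimate the inner sum by Fourier analysis when $M$ has small rank, and by absolute values otherwise.

By orthogonality, the inner sum is the average, over all $m$-tuples of characters $\chi_1,\dots,\chi_m$, of
\[
\prod_{j=1}^k\ \sum_{y\in E}\omega(y)\prod_l\chi_l(y)^{M_{lj}}.
\]
Every Fourier coefficient of $\omega$ has absolute value at most $p^{-\alpha n}$, so the inner sum has absolute value at most $p^{-\alpha nk}$. There are at most $p^{(m+k)t}\le p^{nt}$ matrices of rank at most $t$. Hence the matrices of rank at most $\alpha k/2$ contribute at most $p^{-\alpha nk/2}\le V^{-\alpha k/2}$ to \eqref{eq:expand}.

If $M$ has larger rank and $Mx=0$, then $\nu(x)>\alpha k/2$. So the remaining matrices contribute at most
\[
V^{-\alpha k/2}\sum_{x\in E^k}(Vp^m)^{\nu(x)}\prod_j(\sigma+\sigma_0)(x_j).
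\]
Expand the product into $2^k$ terms, and in each term list first the entries distributed according to $\sigma$. Each subsequent entry is uniform, so it lies in the span of its predecessors with conditional probability at most $p^{k-n}$. It therefore multiplies the expectation of $(Vp^m)^\nu$ by at most $1+Vp^{m+k-n}\le2$. By \eqref{eq:nullity}, the last display is at most $V^{-\alpha k/2}(4Q)^k$.
\end{proof}

We have two ways to verify \eqref{eq:nullity}. The first needs a margin of $p^k$ in the size of the support. The second needs no margin, and this is what allows $k$ to be proportional to $n$ while $V$ is polynomial in $n$.

\begin{lem}\label{lem:nullity}
Condition \eqref{eq:nullity} holds in each of the following cases.
\begin{enumerate}
\item[(i)] $\sigma(y)\le(Vp^{m+k})^{-1}$ for all $y\in E$, and $Q=2$.
\item[(ii)] $\sigma$ is uniform on a set $S$ with $|S|=Vp^m$ and
\[
|S\cap(S+w)|\le p^{-4k}|S|\quad\text{for all }w\ne0,
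\]
and $Q=4pk$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i), each entry lies in the span of its predecessors with conditional probability at most $(Vp^m)^{-1}$, and the claim follows as above.

In case (ii), a tuple of rank $r$ contributes $|S|^{-r}$ to the expectation. So the expectation is at most
\begin{equation}\label{eq:flats}
\sum_{r=0}^k|S|^{-r}\sum_U|S\cap U|^k,
\end{equation}
where $U$ runs over the $r$-dimensional subspaces spanned by elements of $S$.

Given $y=(y_1,\dots,y_r)\in S^r$, let $U_i$ be the span of $y_1,\dots,y_i$. Call the index $i$ \emph{crowded} if some coset $cy_i+U_{i-1}$ with $c\in\F_p^\times$ contains two points of $S$. Let $J(y)$ be the number of crowded indices. If $i$ is crowded, then $cy_i+w\in S\cap(S+w-w')$ for some $c$ and some distinct $w,w'\in U_{i-1}$. Given $y_1,\dots,y_{i-1}$, the proportion of $y_i\in S$ for which this happens is at most $p\cdot p^{2k-2}\cdot p^{-4k}\le p^{-2k}$. Hence
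\begin{equation}\label{eq:crowded}
|S|^{-r}\sum_{y\in S^r}p^{2kJ(y)}\le2^r.
\end{equation}

We claim that every $U$ in \eqref{eq:flats} has an ordered basis $y\in S^r$ with
\begin{equation}\label{eq:flag}
|S\cap U|\le pk\cdot p^{2J(y)}.
\end{equation}
We construct the flag downwards, starting from $U_r=U$. For $i\ge2$, a random hyperplane of $U_i$ contains any given vector of $U_i$ with probability at least $(p+1)^{-1}\ge p^{-2}$. So some hyperplane contains at least $p^{-2}|S\cap U_i|$ points of $S$. Since $S\cap U_i$ spans $U_i$, the span of these points extends to a hyperplane $U_{i-1}$ of $U_i$ which is spanned by elements of $S$. For each $i\ge1$ choose $y_i\in S\cap(U_i\smallsetminus U_{i-1})$, where $U_0=\{0\}$.

By construction, $|S\cap U_i|\le p^2|S\cap U_{i-1}|$ for all $i\ge2$. If $i$ is not crowded, then $|S\cap U_i|\le|S\cap U_{i-1}|+p-1$. The index $1$ is never crowded. Thus $|S\cap U|\le(1+r(p-1))p^{2J(y)}$, which proves \eqref{eq:flag}.

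Different subspaces have different bases. By \eqref{eq:crowded} and \eqref{eq:flag}, the sum \eqref{eq:flats} is at most $(k+1)(2pk)^k\le(4pk)^k$.
\end{proof}

\section{Compact orbits}\label{sec:compact}

We prove the following probabilistic form of Theorem \ref{thm:count}.

\begin{thm}\label{thm:random}
For every $\rho\ge1$ and every sufficiently large prime $p$, there are $C,c,n_0>0$ such that the following holds. Let $\fa$ be a fractional ideal in a totally real field of degree $n\ge n_0$ and discriminant at most $\rho^{2n}$. Let $n/3\le m\le n/2$, and let $\Lambda\subset\fa$ be the preimage of a uniformly random subspace $W\subset\fa/p\fa$ of codimension $m$. Then $\Lambda$ satisfies \eqref{eq:uniform} with probability at least $1-n^{-n}$.
\end{thm}

We fix a prime $p$ with
\[
p^{1/3}-1\ge a_0(\rho),\qquad p>8\rho p^{1/2},\qquad p^{3/4}\ge5p^{1/2}.
\]
In this section constants depend only on $\rho$ and $p$, and $n$ is large. We rescale $\fa$ to have covolume one. Let $\OO$ be the ring of integers, and let $\Gamma$ be the group of units congruent to $1$ modulo $p$. Every lattice between $p\fa$ and $\fa$ is preserved by $\Gamma$ and by translations in $p\fa$. These maps send boxes to boxes of the same volume.

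\subsection{Boxes are pseudorandom}

\begin{lem}\label{lem:pseudo}
There is $\alpha\in(0,1)$ with the following property. Let $B$ be a box of volume $a^n$, where $p^{1/3}\le a\le4p^{1/2}$. Then $\fa\cap B$ maps injectively to $\fa/p\fa$, and its image $S$ satisfies:
\begin{enumerate}
\item[(i)] $\bigl||S|-a^n\bigr|\le2^{-n}a^n$, and $|S|\le p^{3n/4}$.
\item[(ii)] The uniform measure on $S$ has bias at most $p^{-\alpha n}$.
\item[(iii)] $|S\cap(S+w)|\le p^{-\alpha n}|S|$ for all $w\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Applying an element of $A$ to both $\fa$ and $B$, we may assume that $B$ is a cube. Nonzero vectors of $p\fa$ have $N\ge(p/\rho)^n>(2a)^n$. So distinct points of $[-a,a]^n$ are incongruent modulo $p\fa$. This gives the injectivity, and (i) and (ii) follow from Proposition \ref{prop:large}.

If $w\ne0$ and $S\cap(S+w)$ is nonempty, then $w$ has a unique representative $z\in\fa\cap[-a,a]^n$. The set $S\cap(S+w)$ is then the image of $\fa\cap B\cap(B+z)$. By the inequality of arithmetic and geometric means, the box $B\cap(B+z)$ has volume
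\[
\prod_i(a-|z_i|)\le\bigl(a-N(z)^{1/n}\bigr)^n\le(a-\rho^{-1})^n.
\]
By Proposition \ref{prop:large}(i) it contains at most $2(a-\rho^{-1})^n$ points of $\fa$. This proves (iii).
\end{proof}

\subsection{Reduction to finitely many boxes}

\begin{lem}\label{lem:net}
Let $p^{1/3}\le a\le4p^{1/2}$ and $0<\vre\le1$. There is a family $\mathcal F$ of at most $(C_1n/\vre)^{2n}$ boxes, whose volumes differ from $a^n$ by at most $\vre a^n/10$, with the following property. For every box $B$ of volume $a^n$ there are $u\in\Gamma$, $z\in p\fa$ and $B^-,B^+\in\mathcal F$ such that
\[
B^-\subset uB+z\subset B^+.
\]
\end{lem}

\begin{proof}
Put $\eta=\vre/(100n)$. Let the sides of $B$ be $at_i$, so that $\prod t_i=1$. By Minkowski's theorem there is a nonzero $x\in\OO$ with $|x_i|\le\rho t_i$ for all $i$. In particular $1\le N(x)\le\rho^n$. By Lemma \ref{lem:modules}, such elements fall into at most $(4\rho^3p)^n$ orbits of $\Gamma$. Multiplying $B$ and $x$ by an element of $\Gamma$, we may assume that $x$ belongs to a fixed set of representatives.

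The numbers $s_i=\log(\rho t_i/|x_i|)$ are nonnegative, and their sum is at most $n\log\rho$. So the vector $(\lfloor s_i/\eta\rfloor)_i$ takes at most $(e(1+\eta^{-1}\log\rho))^n$ values. It follows that the sides of $B$ lie in the intervals $[\ell_i,e^\eta\ell_i]$, where $\ell$ is one of $(C'/\eta)^n$ fixed vectors with $e^{-\eta n}a^n\le\prod\ell_i\le a^n$.

For each such $\ell$, a box with sides $\eta\ell_i$ embeds in the torus $\R^n/p\fa$. Choose a maximal disjoint collection of translates of this box in the torus. It has at most $(p/\eta)^n$ members, and we lift their centers to $\R^n$. By maximality, after a translation by $p\fa$ the center of $B$ differs from one of these centers $y$ by at most $\eta\ell_i$ in the $i$th coordinate, for every $i$. Take $B^-$ to be the open box centered at $y$ with sides $(1-2\eta)\ell_i$. Take $B^+$ to be the closed box centered at $y$ with sides $(1+4\eta)\ell_i$.
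\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Let $\alpha$ be as in Lemma \ref{lem:pseudo}. Put $\gamma=\alpha^2/100$, and choose an even integer $k$ with $\alpha n/5\le k\le\alpha n/4$. Let $C_2$ be a large constant.

\medskip
\noindent\textbf{Step 1.} Fix a power of two $V$ with $n^{C_2}\le V\le2^n$, and put $\vre=V^{-\gamma}$. Apply Lemma \ref{lem:net} with $a^n=Vp^m$. Each $B'\in\mathcal F$ satisfies the hypothesis of Lemma \ref{lem:pseudo}. Let $S$ be the corresponding set, so that $\#(\Lambda\cap B')=|S\cap W|$ and $|S|p^{-m}\ge V/2$.

We apply Proposition \ref{prop:moment} and Lemma \ref{lem:nullity}(ii), with $|S|p^{-m}$ in place of $V$. By Markov's inequality,
\[
\Pr\Bigl(\Bigl|\frac{p^m|S\cap W|}{|S|}-1\Bigr|>\frac\vre4\Bigr)\le4\Bigl(\frac{64pk}{\vre\,(V/2)^{\alpha/2}}\Bigr)^k\le4V^{-\alpha k/4}\le4V^{-\alpha^2n/20}.
\]
The probability that this event occurs for some member of $\mathcal F$ is at most
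\[
4(C_1n)^{2n}\,V^{2\gamma n-\alpha^2n/20}\le n^{-3n},
\]
provided $C_2$ is large enough. Suppose it occurs for no member. Since $2^{-n}\le\vre/10$, we then have $|\#(\Lambda\cap B')-V|\le\vre V$ for all $B'\in\mathcal F$. By Lemma \ref{lem:net},
\begin{equation}\label{eq:dyadic}
|\#(\Lambda\cap B)-V|\le V^{1-\gamma}\quad\text{for every box with }\Vol_\Lambda(B)=V.
\end{equation}
There are at most $n$ values of $V$. So with probability at least $1-n^{-n}$, \eqref{eq:dyadic} holds for all of them.

\medskip
\noindent\textbf{Step 2.} Assume this, and let $B$ be any box with $v=\Vol_\Lambda(B)\ge n^C$. The lattice $\Lambda$ is $p\rho$-regular. Put $a_1=a_0(p\rho)$. If $v\ge a_1^n$, then \eqref{eq:uniform} follows from Proposition \ref{prop:large}(i).

Otherwise put $\beta=1/\log_2a_1\le\frac1{10}$, and let $V$ be the largest power of two not exceeding $v^\beta$. Then $n^{C_2}\le V\le2^n$ if $C$ is large. Slice $B$ into boxes with $\Vol_\Lambda=V$ and one remainder, which is contained in a box of that volume. By \eqref{eq:dyadic},
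\[
|\#(\Lambda\cap B)-v|\le vV^{-\gamma}+2V\le v^{1-\beta\gamma/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
For $n\ge n_0$, apply Theorem \ref{thm:random} with $\fa=\OO$. For $2\le n<n_0$, take $\Lambda=\OO$ and use Proposition \ref{prop:large}(i), after enlarging $C$ so that $2^C\ge a_0^{n_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mordell}]
Apply Theorem \ref{thm:count} to the fields of Proposition \ref{prop:tower}. After enlarging $C$, every open box with $\Vol_\Lambda\ge n^C$ contains at least two points of $\Lambda$. Hence $\kappa(\Lambda)\le n^C2^{-n}$. For general $n$, write $n$ as a sum of distinct powers of two, and use \eqref{eq:product} and $\kappa_1=1$.
\end{proof}

\section{Generic values}\label{sec:generic}

We recall the description of homogeneous measures given in \cite[\S\S3--4]{SW1}. Let $F$ be a totally real field of degree $d$, and let $n=rd$. Embed $F^r$ in $(\R^r)^d=\R^n$, and let $\Lambda\subset F^r$ be a subgroup of rank $n$. Let $H$ be the identity component of $\GL_r(\R)^d\cap\SL_n(\R)$. After rescaling $\Lambda$, the orbit $H\Lambda$ is closed and carries an $H$-invariant probability measure $\mu$. Up to permutations and sign changes of the coordinates, every $A$-invariant homogeneous probability measure arises in this way. We have $H\ne A$ exactly when $r\ge2$. Since $\kappa$ is invariant under homotheties and sign changes,
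\begin{equation}\label{eq:sup}
\kappa_\mu=\sup\{\kappa(g\Lambda):g\in\GL_r(\R)^d\}.
\end{equation}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
If $r\ge2$, then $\kappa_\mu\ge2^{1-n}$.
\end{prop}

\begin{proof}
Write $F^r=F^{r-1}\times F$. Let $\Lambda'=\Lambda\cap F^{r-1}$, and let $\Lambda''$ be the projection of $\Lambda$ to $F$. For $u\in(F\otimes\R)^{r-1}$, define $g_u(x,y)=(x+yu,y)$. Choose a lattice $M\subset F^{r-1}$ with $\Lambda''M\subset\Lambda'$, and let $u$ be uniformly distributed modulo $M$.

A nonzero $y\in\Lambda''$ has no vanishing coordinate, so $yu$ is uniformly distributed modulo $\Lambda'$. Let $B=B'\times B''$ be a product of symmetric cubes. The expected number of points of $g_u\Lambda\cap B$ with $y\ne0$ is therefore
\[
\Vol_{\Lambda'}(B')\cdot\bigl(\#(\Lambda''\cap B'')-1\bigr).
\]
Fix $v<2$, and let $B''$ grow and $B'$ shrink while keeping $\Vol_\Lambda(B)=v$. The expectation tends to $v$, and eventually $B'\cap\Lambda'=\{0\}$. Nonzero lattice points in $B$ come in pairs, so $B$ is admissible for some $g_u\Lambda$. Now use \eqref{eq:sup}.
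\end{proof}

\subsection{The upper bound}
We now take $r=2$. A \emph{block body} is a product $\BB=\BB_1\times\dots\times\BB_d$ of closed parallelograms centered at the origin of $\R^2$. The image of a closed symmetric box under $\GL_2(\R)^d$ is a block body. So by \eqref{eq:sup}, the upper bound we want is a consequence of the following result.

\begin{thm}\label{thm:ranktwo}
For every $\rho\ge1$ there is $C$ with the following property. If $F$ is totally real of degree $d$ and discriminant at most $\rho^{2d}$, and $n=2d$, then some lattice $\Lambda\subset F^2$ has a nonzero point in every block body $\BB$ with
\[
\Vol_\Lambda(\BB)\ge\exp\bigl(C\sqrt{n\log n}\bigr).
\]
\end{thm}

Block bodies do not form a compact family modulo the stabilizer of $\Lambda$, and we construct $\Lambda$ in two stages. The first stage, modulo a prime $p$, controls the cusps. The second, modulo a much larger prime $q$, deals with the compact part. We choose $p$ in terms of $\rho$, and then $q$ in terms of $\rho$ and $p$. We then assume that $d$ is large, since bounded $d$ is covered by Minkowski's theorem.

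Let $\OO$ be the ring of integers of $F$. A \emph{line} is a one-dimensional $F$-subspace $L\subset F^2$. A generator of $L$ identifies its real span $L_\R$ with $\R^d$, and the notion of a box in $L_\R$ does not depend on the generator. The same applies to $\R^n/L_\R$. The sections of a block body parallel to $L_\R$ are boxes, and the central section has the largest volume.

\begin{lem}\label{lem:lines}
There are a constant $C_0$ and a lattice $\Lambda_1$ with $p\OO^2\subset\Lambda_1\subset\OO^2$, such that the following holds for every line $L$. Every box in $L_\R$ whose volume $v$ relative to $\Lambda_1\cap L$ is at least $d^{C_0}$ contains between $2$ and $2v$ points of $\Lambda_1\cap L$.
\end{lem}

\begin{proof}
Let $p$ be as in Theorem \ref{thm:random}, with $p^2>8\rho^3$. Put $m_1=\lfloor d/2\rfloor$. Let $\Lambda_1$ be the preimage of the kernel of a uniformly random linear map $\Phi:(\OO/p\OO)^2\to\F_p^{m_1}$.

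For each line $L$ we have $\OO^2\cap L=\fa z$, where $z\in F^2$ and $\fa$ belongs to a fixed set of ideal class representatives. Multiplication by $z$ induces an injective $\OO$-linear map $\iota:\fa/p\fa\to(\OO/p\OO)^2$. It also identifies $\Lambda_1\cap L$ with the preimage in $\fa$ of $\ker(\Phi\iota)$. Since $\fa/p\fa$ is a cyclic module, Lemma \ref{lem:modules} shows that there are at most $(4\rho^3p^2)^d$ pairs $(\fa,\iota)$.

For a fixed pair, $\Phi\iota$ is a uniformly random linear map. Its rank is at most $m_1-8$ with probability at most $p^{8m_1-8d}\le p^{-4d}$. Conditioned on any larger value of the rank, its kernel is a uniformly random subspace to which Theorem \ref{thm:random} applies. So the probability that the conclusion fails for some line is at most
\[
(4\rho^3p^2)^d\,(p^{-4d}+d^{-d})<1.\qedhere
\]
\end{proof}

Fix $\Lambda_1$, and put $m=\lfloor3d/2\rfloor$. Call a block body \emph{free} if it contains no nonzero point of $q\Lambda_1$.

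\begin{lem}\label{lem:free}
If $q$ is large enough, there is $\alpha\in(0,1)$ such that the following holds. Let $\BB$ be a free block body such that $v=\Vol_{\Lambda_1}(\BB)$ lies in $[q^m,2^dq^m]$. Let $\sigma$ be the image in $\Lambda_1/q\Lambda_1$ of the uniform probability measure on $\Lambda_1\cap\BB$. Then:
\begin{enumerate}
\item[(i)] $\#(\Lambda_1\cap\BB)\ge v/2$, and $\sigma$ has bias at most $q^{-\alpha n}$.
\item[(ii)] $\Lambda_1\cap\BB$ is not contained in a line.
\item[(iii)] $\sigma(y)\le4d^{C_0}/v$ for all $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be any line, and let $\pi:\R^n\to\R^n/L_\R$ be the projection. Each of $\Lambda_1\cap L$ and $\pi(\Lambda_1)$ lies between $p\mathfrak b$ and $\mathfrak b$ for some fractional ideal $\mathfrak b$, so both are $p\rho$-regular. Let $s$ and $s'$ be the volumes of $\BB\cap L_\R$ and $\pi(\BB)$ relative to these two lattices. Since $\BB$ is free, Minkowski's theorem gives
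\begin{equation}\label{eq:section}
s\le(2q)^d.
\end{equation}
The area of a symmetric parallelogram is at least half the product of a central chord and the width transverse to it. Hence $ss'\le2^dv$.

\medskip
(i) By Minkowski's theorem there is a nonzero $z\in\Lambda_1\cap2v^{-1/n}\BB$. Take $L=Fz$. Then $\BB$ contains $xz$ whenever $\max|x_i|\le v^{1/n}/2$, and $\Lambda_1\cap L\supset p\OO z$. It follows that
\begin{equation}\label{eq:projection}
s\ge(p\rho)^{-d}v^{1/2},\qquad s'\le(2p\rho)^dv^{1/2}.
\end{equation}

Put $a_1=a_0(p\rho)$ and $\theta=(1+q^{-2})^{-1}$. Let $\phi(y)$ be the volume, relative to $\Lambda_1\cap L$, of the section of $\BB$ above $y\in\R^n/L_\R$. The function $\phi$ is a product of even unimodal functions of the individual coordinates. So it is a positive superposition of indicators of boxes, with total weight $\phi(0)=s$. Corollary \ref{cor:all} therefore shows that for every character $\psi$ of $\pi(\Lambda_1)/q\pi(\Lambda_1)$,
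\begin{equation}\label{eq:base}
\Bigl|\sum_{y\in\pi(\Lambda_1)}\psi(y)\phi(y)-\delta_\psi v\Bigr|\le2\theta^dv+2a_1^ds.
\end{equation}

Let $\chi$ be a character of $\Lambda_1/q\Lambda_1$. We sum it over $\Lambda_1\cap\BB$ one section at a time, again using Corollary \ref{cor:all}. The section above $y$ contributes an error of at most $2\theta^d\phi(y)+2a_1^d$. Its main term is zero if $\chi$ is nontrivial on $\Lambda_1\cap L$, and is $\psi(y)\phi(y)$ if $\chi=\psi\circ\pi$. By Lemma \ref{lem:regular}(i) there are at most $1+(p\rho)^ds'$ sections to consider. Together with \eqref{eq:base}, this gives
\[
\sum_{x\in\Lambda_1\cap\BB}\chi(x)=\delta_\chi v+O\Bigl(\theta^dv+(a_1p\rho)^d(1+s+s')\Bigr),
\]
with an absolute implied constant. Recall that $v\ge q^{3d/2-1}$ and that $a_1$ does not depend on $q$. By \eqref{eq:section} and \eqref{eq:projection}, the error is $O(\theta^dv)$ if $q$ is large. This proves (i).

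\medskip
(ii) By \eqref{eq:section} and Lemma \ref{lem:regular}(i), any line contains at most $1+(2qp\rho)^d$ points of $\Lambda_1\cap\BB$. This is less than $v/2$.

\medskip
(iii) Suppose that $z_1,z_2\in\Lambda_1\cap\frac2q\BB$ are independent over $F$. Then $\det(z_1,z_2)$ is a nonzero element of $\OO$. Each factor of $\frac2q\BB$ contains the convex hull of the corresponding components of $\pm z_1$ and $\pm z_2$. So the volume of $\frac2q\BB$ is at least $2^dN(\det(z_1,z_2))\ge2^d$. On the other hand this volume is at most
\[
(2/q)^{2d}\cdot2^dq^{3d/2}\cdot(p\rho)^{2d},
\]
which is less than $1$ for large $q$. Hence $q\Lambda_1\cap2\BB$ lies in a single line $L$.

The points of $\Lambda_1\cap\BB$ in a given class modulo $q\Lambda_1$ therefore lie in one coset of $q(\Lambda_1\cap L)$, and in one section of $\BB$ parallel to $L_\R$. Since $\BB$ is free, Lemma \ref{lem:lines} shows that the central section has volume less than $d^{C_0}$ relative to $q(\Lambda_1\cap L)$. So the section in question is contained in a box of relative volume $d^{C_0}$. By Lemma \ref{lem:lines} again, it contains at most $2d^{C_0}$ points of the coset. Now (iii) follows from (i).
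\end{proof}

Fix such a prime $q$. From now on constants may depend on it. Let $\Gamma_2$ be the kernel of $\GL_2(\OO)\to\GL_2(\OO/pq\OO)$. This group preserves volume, permutes the block bodies, and fixes every lattice between $q\Lambda_1$ and $\Lambda_1$.

\begin{lem}\label{lem:nettwo}
Let $q^m\le v_0\le2^dq^m$. There is a family $\mathcal F$ of at most $n^{3n}$ free block bodies, each with $v_0/2\le\Vol_{\Lambda_1}\le v_0$, such that every free block body $\BB$ with $\Vol_{\Lambda_1}(\BB)=v_0$ contains the image of a member of $\mathcal F$ under an element of $\Gamma_2$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:free}(ii) there is a nonsingular $2\times2$ matrix $g$ over $\OO$ whose columns lie in $\BB$. Write $g^{-1}\BB=\prod P_i$. Each $P_i$ contains the two standard basis vectors. So its area $b_i$ is at least $2$, and $P_i\subset[-b_i,b_i]^2$. Moreover
\[
N(\det g)\prod_ib_i=\Vol(\BB)\le C_3^d
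\]
for a constant $C_3$. Hence both $N(\det g)$ and $\prod b_i$ are at most $C_3^d$.

The coset $\GL_2(\OO)g$ is determined by the submodule of $\OO^2$ spanned by the rows of $g$, which has index $N(\det g)$. By Lemma \ref{lem:modules}, after applying an element of $\Gamma_2$ to $\BB$ we may assume that $g$ is one of at most $(4C_3^3p^4q^4)^d$ fixed matrices.

Put $\eta=1/(8d)$, and let $\pm w_1,\pm w_2$ be the vertices of $P_i$. Choose $w_j'\in\eta\Z^2$ within $\ell^1$-distance $\eta$ of $(1-\eta)w_j$. Let $P_i'$ be the parallelogram with vertices $\pm w_1',\pm w_2'$. The norm with unit ball $P_i$ is dominated by the $\ell^1$-norm. So $P_i'\subset P_i$, and the linear map $w_j\mapsto w_j'$ is within $2\eta$ of the identity in the corresponding operator norm. Thus $P_i'$ has area at least $(1-2\eta)^2b_i$. The block body $g\prod P_i'$ is contained in $\BB$, so it is free, and it has at least half the volume of $\BB$.

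Let $\mathcal F$ consist of the bodies obtained in this way. The vector $(\lfloor\log_2b_i\rfloor)_i$ has positive integer entries with sum $O(d)$, so it takes $e^{O(d)}$ values. For each value there are at most $\prod_iO(db_i)^4$ choices for the vertices. Hence $|\mathcal F|\le e^{O(d)}d^{4d}\le n^{3n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ranktwo}]
Let $\alpha$ be as in Lemma \ref{lem:free}. Choose an even integer $k=O(\sqrt{n\log n})$ such that
\[
4\bigl(16q^{-\alpha k/2}\bigr)^k<n^{-3n}.
\]
Put $v_0=8d^{C_0}q^{m+2k}$, which is at most $2^dq^m$ for large $d$, and let $\mathcal F$ be as in Lemma \ref{lem:nettwo}. Let $\Lambda\subset\Lambda_1$ be the preimage of a uniformly random subspace $W\subset\Lambda_1/q\Lambda_1$ of codimension $m$.

For $\BB\in\mathcal F$, the measure $\sigma$ of Lemma \ref{lem:free} has bias at most $q^{-\alpha n}$ and satisfies $\sigma(y)\le q^{-m-2k}$. Apply Proposition \ref{prop:moment} and Lemma \ref{lem:nullity}(i), with the prime $q$ and with $V=q^k$. This gives
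\[
\Pr\bigl(q^m\sigma(W)\le\tfrac12\bigr)\le4\bigl(16q^{-\alpha k/2}\bigr)^k<n^{-3n}.
\]
So we can choose $W$ such that $q^m\sigma(W)>\frac12$ for all $\BB\in\mathcal F$. Then each member of $\mathcal F$ contains more than $q^{-m}v_0/8>1$ points of $\Lambda$.

By Lemma \ref{lem:nettwo}, every free block body with $\Vol_{\Lambda_1}=v_0$ contains a nonzero point of $\Lambda$. A block body which is not free contains a nonzero point of $q\Lambda_1\subset\Lambda$. Finally, these bodies have
\[
\Vol_\Lambda=q^{-m}v_0=8d^{C_0}q^{2k}=\exp\bigl(O(\sqrt{n\log n})\bigr).\qedhere
\]
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The lower bound is Proposition \ref{prop:lower}. For the upper bound, apply Theorem \ref{thm:ranktwo} to the field of degree $n/2$ given by Proposition \ref{prop:tower}, and use \eqref{eq:sup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
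For (i), let $\Lambda$ be the lattice constructed for Theorem \ref{thm:mordell}, so that $\kappa(\Lambda)\le x$. The group $\SL_n(\Z[1/2])$ is dense in $\SL_n(\R)$, the function $\kappa$ is lower semicontinuous, and $\kappa(\Z^n)=1$. Hence there is a lattice $\Lambda'$ with $\kappa(\Lambda')>\frac12$ which contains some $2^j\Lambda$ with index a power of two.

Join $\Lambda'$ to $2^j\Lambda$ by a descending chain of lattices, each of index two in the previous one. All of them lie in the same number field. A box which is admissible for a lattice is admissible for its sublattices, so $\kappa$ decreases by at most a factor of two at each step. The last lattice in the chain with $\kappa>x$ therefore has $\kappa\le2x$.

For (ii), recall from \cite{SW1} that when $H\ne A$, the value $\kappa_\mu$ is the limit of a strictly increasing sequence of Mordell constants of number field lattices. Apply this to the measure constructed in the proof of Theorem \ref{thm:generic}.
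\end{proof}

\end{document}
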